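\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\vp}{\varphi}
\numberwithin{equation}{section}

\begin{document}

\title{Secondary bifurcations of uniformly rotating analytic patches for active scalars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $m\ge3$ the branch of $m$-fold rotating vortex patches that issues from the disk carries infinitely many secondary bifurcations to rotating patches with analytic boundary. The corresponding result was known for $m=2$, where the branch consists of the Kirchhoff ellipses. Our theorem also holds for the generalized surface quasi-geostrophic equation with small $\al$. Along the way we continue the $m$-fold branches, for all $0\le\al<1$, until the relative velocity on the boundary degenerates.

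\vskip 0.3cm
\textit{Keywords: secondary bifurcation, Morse index, analyticity, V-states, patches, surface quasi-geostrophic, Euler}
\end{abstract}

\section{Introduction}

The purpose of this paper is to show that the bifurcation of new rotating patches from the Kirchhoff ellipses has a counterpart on every branch of rotating patches that starts at the disk. We consider the active scalar equations
\begin{align*}
\omega_t+u\cdot\nabla\omega=0,\qquad u=-\nabla^\perp(-\Delta)^{-1+\frac\al2}\omega,\qquad (x,t)\in\R^2\times\R,
\end{align*}
with $0\le\al<1$. For $\al=0$ this is the Euler equation, and for $\al>0$ it is the generalized surface quasi-geostrophic (gSQG) equation. A V-state is a solution $\omega=\mathbf 1_{D(t)}$ in which $D(t)$ turns rigidly with constant angular velocity $\Omega$.

Ellipses are V-states of the Euler equation. Deem and Zabusky \cite{DZ} found $m$-fold symmetric V-states numerically, and Burbea \cite{Bu} obtained them by bifurcation from the disk, the ellipses being the branch $m=2$. Hmidi, Mateu and Verdera \cite{HMV} completed his proof and showed that the boundaries are smooth near the disk.

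Castro, C\'ordoba and G\'omez-Serrano \cite[Theorem 1.1]{CCG} proved that curves of analytic V-states bifurcate from the ellipses at an infinite sequence of aspect ratios. Hmidi and Mateu \cite{HM} obtained these curves in H\"older spaces, and Kamm \cite{Ka} had computed the first ones. Thus the branch $m=2$ has infinitely many secondary bifurcations. Both proofs depend on explicit formulas for the branch and for its linearized operator. No such formulas are available for $m\ge3$.

Away from the disk, Hassainia, Masmoudi and Wheeler \cite{HMW} continued Burbea's branches, within the class of polar graphs, until the minimum on the boundary of the angular component of the relative velocity tends to zero. They also proved that the boundaries remain analytic. The computations of Wu, Overman and Zabusky \cite{WOZ} suggest that the branches with $m\ge3$ end at patches with right angles. Wang, Zhang and Zhou \cite{WZZ} showed that the singular points of Lipschitz V-states are right angles, and Huang, Tong and Zheng \cite{HTZ} constructed V-states with such corners for $m\ge12$. Whether the branches converge to them is open. See also \cite{CLG} for a non-convex analytic example and \cite{Hm} for a survey. To our knowledge, no secondary bifurcation has been proved on any branch with $m\ge3$.

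For the gSQG equation, local branches were constructed by Hassainia and Hmidi \cite{HH} when $\al<1$ and by Castro, C\'ordoba and G\'omez-Serrano \cite{CCG0} when $1\le\al<2$. Their analyticity near the disk is \cite[Theorem 1.2]{CCG}. We are not aware of a global continuation of these branches.

Our main result, Theorem \ref{thm:main}, gives infinitely many secondary bifurcations for each $m\ge3$. It requires no information on the limiting shape of the patches.

\subsection{The contour equations}

We identify $\R^2$ with $\mathbb C$, so that $x^\perp=ix$. Let
\begin{align*}
K(x)=-\frac1{2\pi}\log|x|\quad(\al=0),\qquad K(x)=c_\al(|x|^{-\al}-1),\quad c_\al=\frac{\Gamma(\frac\al2)}{2^{2-\al}\pi\Gamma(1-\frac\al2)}\quad(\al>0).
\end{align*}
Up to an additive constant, $K$ is the fundamental solution of $(-\Delta)^{1-\al/2}$. It is continuous in $\al$, since $\al c_\al\to\frac1{2\pi}$ as $\al\to0$.

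Let $D$ be the interior of a $C^1$ Jordan curve, with outer normal $\nu$ and tangent $\tau=\nu^\perp$. The stream function and the relative stream function are
\begin{align*}
\psi_D=-K*\mathbf 1_D,\qquad \Psi=\psi_D-\frac\Omega2|x|^2 .
\end{align*}
Both are $C^1$, and by the divergence theorem
\begin{align}\label{grad}
\nabla\Psi(x)=\int_{\pa D}K(x-y)\nu(y)\,ds(y)-\Omega x .
\end{align}
The pair $p=(\Omega,D)$ is a V-state when $\Psi$ is constant on $\pa D$. In that case we set
\begin{align*}
a=\pa_\nu\Psi|_{\pa D},\qquad R=\max_{\pa D}|x|,\qquad \delta(p)=R^{\al-1}\min_{\pa D}a .
\end{align*}
In the rotating frame, the velocity on $\pa D$ is $a\tau$. Dilating by a factor $\kappa$ gives a V-state with angular velocity $\kappa^{-\al}\Omega$ and the same $\delta$. Hence $\delta$ is a scale invariant measure of the distance to stagnation.

\subsection{Functional spaces}

We work in the set
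\begin{align*}
\cS=\{\text{V-states }(\Omega,D):\ \Omega>0,\ |D|=\pi,\ D\text{ symmetric about the horizontal axis},\ a>0\}.
\end{align*}
The distance between two elements is $|\Omega-\Omega'|$ plus the Hausdorff distance between the boundaries. We say that $p$ is $m$-fold if $D$ is invariant under the rotation by $2\pi/m$. Perturbations of a contour will belong to
\begin{align*}
X=\Big\{h\in C^1(\T):\ h\text{ even},\ \int_\T h=0\Big\},\qquad\T=\R/2\pi\mathbb Z .
\end{align*}

For $p\in\cS$, let $Y_p$ be the space of functions in $L^2(\pa D)$ that have zero mean and are even with respect to the horizontal axis. The second variation of the energy is
\begin{align}\label{Q}
Q_p(\vp)=\int_{\pa D}a\vp^2\,ds-\int_{\pa D}\int_{\pa D}K(x-y)\vp(x)\vp(y)\,ds\,ds,\qquad\vp\in Y_p .
\end{align}
Its Morse index $n(p)$ is the largest dimension of a subspace on which it is negative definite. We call $p$ \emph{nondegenerate} if $\ker Q_p=\{0\}$.

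If $p$ is $m$-fold, then $Y_p$ is the $Q_p$-orthogonal sum of the $m$-fold symmetric functions and of the functions whose average over the $m$ rotations is zero. We denote the Morse indices on these two subspaces by $n^\sharp(p)$ and $n^\perp(p)$, so that $n=n^\sharp+n^\perp$.

\subsection{Theorems and outline of the proofs}

For $k\ge1$ let
\begin{align}\label{lambda}
\lambda_k=\int_\T K(1-e^{i\sigma})\cos(k\sigma)\,d\sigma=\frac{2^{\al-1}\Gamma(1-\al)}{\Gamma(1-\frac\al2)^2}\,\frac{\Gamma(k+\frac\al2)}{\Gamma(k+1-\frac\al2)},\qquad\Omega_k=\lambda_1-\lambda_k .
\end{align}
These are the usual bifurcation speeds \cite{HH}. The $\lambda_k$ are positive and strictly decreasing, and $\lambda_k=\frac1{2k}$ if $\al=0$.

Section \ref{sec:global} contains the construction of the primary branches.

\begin{theorem}\label{thm:global}
Let $0\le\al<1$ and $m\ge2$. There is a continuous, locally injective curve $p(s)=(\Omega(s),D(s))\in\cS$, $s\ge0$, which starts at the unit disk with $\Omega(0)=\Omega_m$, has an analytic reparametrization near each $s$, and satisfies:
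\begin{enumerate}
\item[(a)] $D(s)$ is $m$-fold and has analytic boundary.
\item[(b)] For $s>0$, $|x|$ decreases strictly along the arc of $\pa D(s)$ that goes from $\arg x=0$ to $\arg x=\pi/m$.
\item[(c)] $\delta(p(s))\to0$ as $s\to\infty$.
\end{enumerate}
\end{theorem}

For $\al=0$, the difference with \cite{HMW} is that the curve is allowed to leave the class of polar graphs, and (c) concerns the whole relative velocity.

In Section \ref{sec:secondary} we prove the main theorem.

\begin{theorem}\label{thm:main}
For every $m\ge3$ there is $\al_0(m)>0$ such that the following holds for $0\le\al<\al_0(m)$, and in particular for the Euler equation. The curve of Theorem \ref{thm:global} has infinitely many secondary bifurcation points. More precisely, there are $s_j\to\infty$, $\eta_j>0$ and continuous curves $p_j:[0,1)\to\cS$ with $p_j(0)=p(s_j)$, such that for $t>0$ the patch $p_j(t)$ has analytic boundary and is not similar to any $D(s)$ with $|s-s_j|<\eta_j$. Moreover, the kernel of $Q_{p(s_j)}$ contains a function that is not $m$-fold symmetric.
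\end{theorem}

It rests on the following estimate, which is proved in the same section.

\begin{theorem}\label{thm:index}
\begin{enumerate}
\item[(a)] There are absolute constants $\al_*,C>0$ such that, if $0\le\al<\al_*$, every $p\in\cS$ satisfies
\[\delta(p)\ge\exp\big(-C(1+n(p))^2\big).\]
\item[(b)] Let $m\ge3$. If $p\in\cS$ is $m$-fold and $|x|$ is nonincreasing on the arc from $\arg x=0$ to $\arg x=\pi/m$, the same holds with $n^\perp(p)$ in place of $n(p)$, and with $\al_*$ and $C$ depending on $m$.
\end{enumerate}
\end{theorem}

Section \ref{sec:ellipses} returns to the ellipses. For $k\ge3$, let $r(k)\in(0,1)$ be the aspect ratio found in \cite{CCG,HM}, namely the root of $\frac{2kr}{(1+r)^2}=1+\big(\frac{1-r}{1+r}\big)^k$.

\begin{theorem}\label{thm:ellipses}
\begin{enumerate}
\item[(a)] Let $\al=0$ and $k\ge3$. The branch that bifurcates from the ellipse of aspect ratio $r(k)$ extends to a curve $\R\to\cS$ of analytic V-states, on which ellipses and disks occur only at isolated parameters. Either this curve is periodic, or $\delta\to0$ and $n\to\infty$ at both ends.
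\item[(b)] Let $k\ge3$ be odd and let $\al>0$ be small, depending on $k$. Near that ellipse there is a curve of $2$-fold V-states of the gSQG equation, from which a curve of analytic V-states with no rotational symmetry bifurcates.
\end{enumerate}
\end{theorem}

\begin{rem}
We do not decide whether the curves $p_j$ break the $m$-fold symmetry, nor whether they rejoin the primary curve at other parameter values. They do break the symmetry unless a second $m$-fold branch meets the primary one at $p(s_j)$. We also do not exclude the periodic case in Theorem \ref{thm:ellipses}(a).
\end{rem}

The idea of combining analytic continuation with an unbounded Morse index comes from water waves. It is due to Plotnikov \cite{Pl} and to Buffoni, Dancer and Toland \cite{BDT}; see also Kozlov \cite{Ko}. Shargorodsky \cite{Sh} proved an analogue of Theorem \ref{thm:index}(a) for Stokes waves. The logarithmic mechanism behind that estimate is related to the instability of cross singularities found by Monneau and Weiss \cite{MW}.

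Growth of $n$ alone would not give Theorem \ref{thm:main}, because it could be caused by turning points. We therefore use $n^\perp$, which tends to infinity by Theorem \ref{thm:index}(b) and, as we will show, cannot change at a mere turning point.

\section{Global continuation of the perturbation from disks}\label{sec:global}

We prove Theorem \ref{thm:global} in six steps, which establish the following facts.
\begin{enumerate}
\item The velocity depends analytically on the contour, and V-states with $a>0$ are analytic.
\item A lower bound for $a$ gives compactness.
\item Locally, $\cS$ is the critical set of an analytic family of functions of finitely many variables.
\item Exactly one arc bifurcates from the disk at each $\Omega_k$.
\item Such an arc continues to a curve that is either periodic or proper.
\item Monotonicity is preserved and rules out the periodic case.
\end{enumerate}

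\subsection{Step 1}

Let $U\subset C^1(\T,\R^2)$ be the open set of positively oriented embeddings. For $z\in U$ put
\begin{align*}
S[z]k(\sigma)=\int_\T K(z(\sigma)-z(\sigma'))k(\sigma')\,d\sigma',\qquad V(\Omega,z)=-S[z](z'^\perp)-\Omega z .
\end{align*}
By \eqref{grad}, $V=\nabla\Psi\circ z$.

\begin{lemma}\label{lem:V}
The map $S$ is analytic from $U$ to the compact operators on $C^0(\T)$, and to those on $L^2(\T)$. The map $V$ is analytic with values in $C^0$, and $D_zV:C^1\to C^0$ is compact. As $\al\to0$, these maps and their derivatives converge locally uniformly to those for $\al=0$.
\end{lemma}

\begin{proof}
Write $|z(\sigma)-z(\sigma')|^2=\ell^2A[z]$, where $\ell=|e^{i\sigma}-e^{i\sigma'}|$. Then $A$ is a bounded quadratic map from $C^1$ to $C^0(\T^2)$, and $A[z]>0$ for $z\in U$. The kernel of $S[z]$ is
\begin{align*}
\al c_\al\Big(\frac{\ell^{-\al}-1}{\al}A^{-\al/2}+\frac{A^{-\al/2}-1}\al\Big),
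\end{align*}
or the limit of this expression if $\al=0$. The factor that contains $\ell$ is an $L^1$ convolution kernel, continuous in $\al$ with values in $L^1$. The other factors are analytic functions of $A$ in the algebra $C^0(\T^2)$. This gives analyticity and continuity in $\al$. Next,
\begin{align*}
D_zV\zeta=-S[z](\zeta'^\perp)-\int_\T\nabla K(z(\sigma)-z(\sigma'))\cdot(\zeta(\sigma)-\zeta(\sigma'))\,z'^\perp(\sigma')\,d\sigma'-\Omega\zeta .
\end{align*}
In $S[z]$ and in the last integral, the region $\ell<\ep$ contributes an operator of norm $O(\ep^{1-\al}|\log\ep|)$. After this region is cut off smoothly the kernels are continuous, and compactness follows from the Arzel\`a--Ascoli theorem.
\end{proof}

The proof of the next lemma uses the parameter trick of Angenent \cite{An}. For $\al=0$ the statement is essentially in \cite{HMW}.

\begin{lemma}\label{lem:analytic}
A V-state with $C^1$ boundary and $a>0$ has analytic boundary.
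\end{lemma}

\begin{proof}
Parametrize $\pa D$ proportionally to the time of a particle in the rotating frame. Then $z\in U$ is a zero of $H(z)=z'-\kappa V(\Omega,z)^\perp$ for some constant $\kappa>0$. The map $H:U\to C^0$ is analytic and commutes with translations in $\sigma$. By Lemma \ref{lem:V}, $DH(z)$ is Fredholm.

Let $P$ be a Fourier truncation that is injective on $\ker DH(z)$, and let $B$ be a bounded left inverse of $(DH(z),P)$. Then $\Theta=B\circ(H,P)$ is an analytic diffeomorphism near $z$. For small $t$,
\[z(\cdot+t)=\Theta^{-1}\big(B(0,Pz(\cdot+t))\big).\]
The right side is analytic in $t$, because $Pz$ is a trigonometric polynomial. Evaluating at any $\sigma$, we see that $z$ is analytic.
\end{proof}

\subsection{Step 2}

We have $|\nabla K|\le C|x|^{-1-\al}$ and $|\nabla^2K|\le C|x|^{-2-\al}$. Let $D$ lie in the unit disk, and let $|x|,|y|\le2$ and $d=|x-y|\le\frac12$. Splitting the integral for $\nabla\psi_D$ at distance $2d$ from $x$ gives
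\begin{align}\label{modulus}
|\nabla\psi_D(x)|\le C,\qquad|\nabla\psi_D(x)-\nabla\psi_D(y)|\le Cd^{1-\al}\min\Big\{\log\frac1d,\frac1\al\Big\}.
\end{align}
The constant is uniform for $\al\le\frac12$.

Consider a V-state with $\Omega>0$, $a>0$ and $R=1$. At a boundary point with $|x|=1$ we have $a=x\cdot\nabla\psi_D-\Omega$. Also $0=\int_{\pa D}\Psi\nu\,ds=\int_D\nabla\Psi=-\Omega\int_Dx$, since $\nabla K$ is odd. Therefore
\begin{align}\label{basic}
\Omega\le C,\qquad\int_Dx\,dx=0,\qquad\operatorname{diam}\pa D\ge1 .
\end{align}

\begin{lemma}\label{lem:compact}
Let $(\Omega_j,D_j)$ be V-states contained in a fixed ball, with $\Omega_j$ bounded and $a_j\ge c>0$. There are a subsequence and a V-state $(\Omega,D)$ with $a\ge c$ such that $\Omega_j\to\Omega$ and the $\pa D_j$ are normal graphs over $\pa D$ of functions that tend to $0$ in $C^1$.
\end{lemma}

\begin{proof}
Subtract constants so that $\Psi_j=0$ on $\pa D_j$. By \eqref{modulus} and scaling, we may assume that $\Psi_j\to\Psi$ in $C^1$ on a larger ball, that $\Omega_j\to\Omega$, and that $\pa D_j$ converges in the Hausdorff distance to a compact connected set $\Sigma$. On $\Sigma$ we have $\Psi=0$ and $|\nabla\Psi|\ge c$.

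Each point of $\Sigma$ is the center of an open rectangle in which, for large $j$, the set $\{\Psi_j=0\}$ is a single graph, converging in $C^1$ to the graph $\{\Psi=0\}$. The curve $\pa D_j$ meets the rectangle and is open and closed in $\{\Psi_j=0\}$, so it contains the whole graph. Hence $\Sigma$ is a $C^1$ Jordan curve, and $\pa D_j\to\Sigma$ in $C^1$ with a single sheet.

Let $D$ be the interior of $\Sigma$. Then $\mathbf 1_{D_j}\to\mathbf 1_D$ almost everywhere, so $\Psi$ is the relative stream function of $(\Omega,D)$ up to a constant. By Lemma \ref{lem:analytic}, $\Sigma$ is analytic, and we can write $\pa D_j$ in its normal coordinates.
\end{proof}

In particular, convergence in $\cS$ implies $C^1$ convergence of the boundaries. Indeed, if $p_j\to p$ in $\cS$, the area constraint forces $\mathbf 1_{D_j}\to\mathbf 1_D$ almost everywhere. Then $\nabla\Psi_j\to\nabla\Psi$ locally uniformly, and the lemma applies.

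\subsection{Step 3}

Fix $p=(\Omega_0,D)\in\cS$. The construction below also applies to the unit disk with $\Omega_0=0$. Let $\gamma\in U$ be a constant speed parametrization of $\pa D$ with $\gamma(-\sigma)=\overline{\gamma(\sigma)}$, and let $\varkappa$ be the curvature. We introduce the analytic coordinates
\begin{align*}
Z(\sigma,t)=\gamma(\sigma)+\varrho(\sigma,t)\nu(\sigma),\qquad|\gamma'|\Big(\varrho+\frac{\varkappa}2\varrho^2\Big)=t,\qquad \varrho(\sigma,0)=0,
\end{align*}
in which the area element is $d\sigma\,dt$. For small $h\in X$, the curve $z_h(\sigma)=Z(\sigma,h(\sigma))$ bounds a domain $D_h$ of area $\pi$. Let $\Psi$ be the relative stream function of $(\Omega,D_h)$, let $\Pi_0$ denote subtraction of the mean, and set
\begin{align*}
E(\Omega,h)=\frac12\int_{D_h}\psi_{D_h}-\frac\Omega2\int_{D_h}|x|^2,\qquad F(\Omega,h)=\Pi_0(\Psi\circ z_h).
\end{align*}
Since $\pa_\sigma F=V(\Omega,z_h)\cdot z_h'$, the map $F$ is analytic with values in $X$. By Step 2, its zeros near $(\Omega_0,0)$ correspond homeomorphically to a neighborhood of $p$ in $\cS$. We call this the \emph{chart} at $p$. If $p$ is $m$-fold, the rotations act in the chart as shifts by multiples of $2\pi/m$.

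Differentiating, we find
\begin{align}\label{lin}
D_hE\,k=\int_\T Fk\,d\sigma,\qquad D_hF\,k=\Pi_0\big(bk-S[z_h]k\big),\qquad b=V(\Omega,z_h)\cdot\pa_tZ(\sigma,h).
\end{align}
At a zero of $F$ we have $b=a/|z_h'|>0$, and therefore
\[\int_\T k\,D_hFk\,d\sigma=Q_{(\Omega,D_h)}(\vp),\qquad\text{where }\vp\,ds=k\,d\sigma .\]
At such a zero $z_h$ is smooth. Hence $b$ is smooth, and $S[z_h]$ is compact on $C^1$, because its commutator with $\pa_\sigma$ has a weakly singular kernel. The map $k\mapsto\Pi_0(bk)$ is invertible on functions of zero mean. Thus $D_hF$ is Fredholm of index zero on $X$. Being symmetric, it has as range the orthogonal complement of its kernel in $X$. It follows that its kernel in the $L^2$ closure of $X$ is the same.

On that closure, $D_hF$ is a positive definite operator plus a compact one, and it is norm continuous in $(\Omega,h)$. So $n$ is finite, and it is locally constant near nondegenerate points. The same is true of $n^\sharp$ and $n^\perp$ among $m$-fold V-states.

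We call a V-state \emph{regular} if the full derivative $DF$ is onto. This means that no nonzero $\vp\in\ker Q$ is orthogonal to $|x|^2$, so it does not depend on the chart.

We now perform the Lyapunov--Schmidt reduction. Let $N=\ker D_hF(\Omega_0,0)$ and let $\Pi$ be the orthogonal projection onto $N$. For small $\xi\in N$ and $\Omega$ near $\Omega_0$, the equation $(I-\Pi)F(\Omega,\xi+w)=0$ has a unique small solution $w(\Omega,\xi)\in X\cap N^\perp$, which is analytic. Put
\begin{align*}
e(\Omega,\xi)=E(\Omega,\xi+w),\qquad g(\Omega,\xi)=\nabla_\xi e=\Pi F(\Omega,\xi+w).
\end{align*}
The points $p'\in\cS$ near $p$ correspond to the zeros of $g$. Such a point is nondegenerate if and only if $\det D_\xi g\ne0$, and regular if and only if $Dg$ is onto.

At $p'$, the Hessian of $E$ restricted to $N^\perp$ is nondegenerate and has index $n(p)$. The graph of $D_\xi w$ is orthogonal to $N^\perp$ with respect to this Hessian, and on the graph the Hessian equals $D_\xi^2e$. Hence
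\begin{align}\label{schur}
n(p')=n(p)+\operatorname{ind}D^2_\xi e .
\end{align}

\subsection{Step 4}

In the chart at the unit disk we have $z_h=\sqrt{1+2h}\,e^{i\sigma}$ and $F(\Omega,0)=0$. On the unit circle $a=\lambda_1-\Omega$, so \eqref{lin} gives
\[D_hF(\Omega,0)\cos(k\sigma)=(\Omega_k-\Omega)\cos(k\sigma).\]
At $\Omega_k$ we argue as in the Crandall--Rabinowitz theorem \cite{CR}. The space $N$ is one dimensional, and $g=\xi\tilde g$ with $\tilde g=0$ and $\pa_\Omega\tilde g\ne0$ at $(\Omega_k,0)$. So the zeros of $F$ near $(\Omega_k,0)$ form the line $h=0$ and one analytic curve
\begin{align}\label{local}
\beta_k(\ep)=\big(\Omega_k+O(\ep),\ \ep\cos(k\sigma)+O(\ep^2)\big),
\end{align}
whose points with $\ep\ne0$ are regular. The reduction can also be done among $2\pi/k$-periodic functions, so $\beta_k$ is $k$-fold by uniqueness. Again by uniqueness, $\beta_1$ consists of the translates of the disk, with $\Omega=\Omega_1=0$.

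\begin{lemma}\label{lem:proper}
A sequence of noncircular elements of $\cS$ with $\inf\delta>0$ has a subsequence that converges in $\cS$.
\end{lemma}

\begin{proof}
Rescale to $R=1$ and apply \eqref{basic} and Lemma \ref{lem:compact}. The limit has positive area, so we can scale back. We obtain a limit $(\Omega,D)$, with centroid at the origin, which belongs to $\cS$ unless $\Omega=0$.

G\'omez-Serrano, Park, Shi and Yao \cite{GPSY} proved that, for $0\le\al<2$, a simply connected V-state with $C^1$ boundary and $\Omega\le0$ is a disk. So if $\Omega=0$, then $D$ is the unit disk. This is impossible, because all the zeros of $F$ near $(\Omega_1,0)$ are disks.
\end{proof}

\subsection{Step 5}

By an \emph{arc through} $p_0$ we mean an injective map $\beta:(-\ep,\ep)\to\cS$ with $\beta(0)=p_0$ that is analytic in the chart at $p_0$. The next lemma is a version of the continuation theorem of Dancer \cite{Da} and Buffoni and Toland \cite{BT}. We include the proof because we have no global chart.

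\begin{lemma}\label{lem:cont}
Let $\beta$ be an arc through $p_0$ whose other points are regular. There is a continuous map $p:\R\to\cS$ that agrees near each $s$, after a homeomorphic change of parameter, with an arc through $p(s)$. At $s=0$ this arc is $\beta$, with the same orientation. One of the following holds:
\begin{enumerate}
\item[(A)] $p(s)$ leaves every compact subset of $\cS$ as $|s|\to\infty$, and the arc at $s$ is $\beta$ only for $s=0$.
\item[(B)] $p$ is periodic, and the arc at $s$ is $\beta$ only when $s$ is a multiple of the period.
\end{enumerate}
Each of the following properties holds either for all $s$ or on a set with no accumulation point: $p(s)$ is degenerate; $p(s)$ is $m$-fold; $p(s)$ is an ellipse or a disk.
\end{lemma}

\begin{proof}
Fix a point of $\cS$, complexify its reduced map $g$, and decompose the germ of $\{g=0\}$ into irreducible components. Discard those contained in the set where $Dg$ is not onto. Each remaining component is one dimensional on a dense open subset. It is therefore a complex curve, and $Dg$ is onto at all its points except possibly the center. Distinct curves meet only at the center, so a curve with other real points is invariant under conjugation.

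An irreducible curve germ has an injective holomorphic parametrization by a disk, namely its normalization. If the curve is invariant, conjugation lifts to an antiholomorphic involution fixing $0$, which is $t\mapsto\bar t$ in a suitable coordinate. The real points of the curve then form an arc.

Let $\mathcal G$ be the closure in $\cS$ of the set of regular points. We have shown that, near each of its points, $\mathcal G$ is a finite union of arcs that meet only there and are regular elsewhere. At a regular point there is just one arc. Replace each point of $\mathcal G$ by one copy for each of its arcs. This gives a one dimensional topological manifold without boundary and a proper map from it to $\cS$.

The complexification of $\beta$ lies in one irreducible component, so $\beta$ is one of the arcs at $p_0$. The connected component of the manifold that contains it is a line or a circle. Parametrizing it by $\R$, periodically in the second case, gives (A) or (B).

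Finally, each of the three properties defines a closed subset of $\cS$, given by analytic equations in the chart at any of its points. By the identity theorem, the accumulation points of the corresponding set of parameters form an open and closed subset of $\R$.
\end{proof}

\subsection{Step 6}

Apply Lemma \ref{lem:cont} to $\beta_m$. Every $p(s)$ is $m$-fold, and (a) follows from Lemma \ref{lem:analytic}. As in \cite{HMW}, we exclude (B) by a nodal property. Here we obtain it from the Perron--Frobenius theorem.

Let $p\in\cS$ be $m$-fold. Let $\mathbb D_m$ be the group generated by the rotation by $2\pi/m$ and by conjugation, and let $W=\{0<\arg x<\pi/m\}$. The rotation has a fixed point in $\overline D$ and none on $\pa D$, so $0\in D$. Each reflection in $\mathbb D_m$ fixes exactly two points of $\pa D$. Hence $J=\pa D\cap\overline W$ is a single arc joining the two sides of $W$. On $\pa D$ define
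\[f=x^\perp\cdot\nu=-x\cdot\tau .\]
This is minus the derivative of $|x|^2/2$ with respect to arclength, and $f(Ox)=\det O\,f(x)$ for $O\in\mathbb D_m$.

Take the scalar product of \eqref{grad} with $x^\perp$. Since $K(x-y)(x-y)^\perp\cdot\nu(y)\,ds(y)$ is an exact differential, we obtain
\begin{align}\label{jacobi}
a(x)f(x)=\int_{\pa D}K(x-y)f(y)\,ds=\int_JG(x,y)f(y)\,ds,\qquad G(x,y)=\sum_{O\in\mathbb D_m}\det O\,K(x-Oy).
\end{align}
Let $k_t^W$ be the Dirichlet heat kernel of $W$. By the method of images,
\[G(x,y)=\frac1{\Gamma(1-\frac\al2)}\int_0^\infty t^{-\al/2}k^W_t(x,y)\,dt>0\qquad(x,y\in W).\]

Let $T_p$ be the operator on $L^2(J)$ with kernel $a(x)^{-1/2}G(x,y)a(y)^{-1/2}$. In a chart, it is unitarily equivalent to $b^{-1/2}S[z_h]b^{-1/2}$ acting on odd $2\pi/m$-periodic functions. So it is compact and self-adjoint, and its two largest eigenvalues $\mu_1\ge\mu_2$ are continuous in $p$. Since the kernel is positive, $\mu_1>\mu_2$ and the first eigenfunction has a strict sign. For the disk, $\mu_1=\lambda_m/(\lambda_1-\Omega)$, which equals $1$ exactly when $\Omega=\Omega_m$. For any other patch $f\not\equiv0$, and \eqref{jacobi} says that $a^{1/2}f$ is an eigenfunction with eigenvalue $1$.

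Let $s_*\in(0,\infty]$ be the first positive parameter at which $D(s)$ is a disk. The set of $s\in[0,s_*)$ with $\mu_1=1$ is closed and contains $0$. It is also open, because near one of its points $\mu_2<1$ while $1$ is an eigenvalue. Hence $\mu_1=1$ on $[0,s_*)$. For $0<s<s_*$, it follows from this and \eqref{jacobi} that $f$ has a strict sign in the interior of $J$. By \eqref{local} and continuity, the sign is positive.

Suppose that $s_*<\infty$. Then $\mu_1=1$ at $s_*$, so $p(s_*)=p(0)$, and by Step 4 the arc at $s_*$ is $\beta_m$. Thus $s_*$ is a period. For small $t>0$, the point $p(s_*-t)=p(-t)$ is then $\beta_m(\ep)$ with $\ep<0$, for which $\int_Jf\,ds<0$. This is a contradiction.

Therefore $s_*=\infty$, which proves (b) and excludes (B). Finally, (c) follows from (A) and Lemma \ref{lem:proper}. \qed

\section{Existence of the secondary bifurcations}\label{sec:secondary}

The argument has five steps. The first three prove Theorem \ref{thm:index}, and the last two deduce Theorem \ref{thm:main}.
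\begin{enumerate}
\item $Q_p$ is bounded above by a local quadratic form.
\item A point where $a$ is small produces many negative directions.
\item In the $m$-fold monotone case, there are many negative directions with zero rotational average.
\item The degenerate parameters of the curve are isolated.
\item A jump of $n^\perp$ forces a new branch.
\end{enumerate}
The indices and $\delta$ are invariant under dilations, so in Steps 1--3 we take $R=1$. In those steps we also assume that $\al\le\frac12$ and that $L=\log(1/\delta)$ is large. For $L$ bounded above, Theorem \ref{thm:index} holds by the choice of $C$.

\subsection{Step 1}

Let $\Lambda=(-\Delta)^{1/2}$. Herbst's inequality \cite{He} in the plane states that
\begin{align}\label{herbst}
\int\frac{|u|^2}{|x|^\al}\,dx\le H_\al\|\Lambda^{\al/2}u\|_{L^2}^2,\qquad H_\al=2^{-\al}\frac{\Gamma(\frac12-\frac\al4)^2}{\Gamma(\frac12+\frac\al4)^2}.
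\end{align}
Note that $H_\al\to H_0=1$ as $\al\to0$. Given a finite set $P$ with $|P|$ points, put $d(x)=\operatorname{dist}(x,P)$ and
\[q_P(v)=|P|H_\al\int_{\R^2}|\nabla v|^2d^\al\,dx-\int_{\pa D}\frac{v^2}a\,ds .\]

\begin{lemma}\label{lem:local}
If $v$ is Lipschitz with compact support and $\vp=v/a$ belongs to $Y_p$, then $Q_p(\vp)\le q_P(v)$.
\end{lemma}

\begin{proof}
The measure $\mu=\vp\,ds$ has zero mass, so the double integral in \eqref{Q} equals $I=\|\Lambda^{\al/2-1}\mu\|^2_{L^2}$. We have
\[2\int_{\pa D}\frac{v^2}a\,ds=2\int v\,d\mu\le I+\|\Lambda^{1-\al/2}v\|_{L^2}^2 .\]
Hence $Q_p(\vp)=\int_{\pa D} v^2/a-I\le\|\Lambda^{-\al/2}\nabla v\|_{L^2}^2-\int_{\pa D} v^2/a$.

Summing translates of \eqref{herbst} gives $\int|u|^2d^{-\al}\le|P|H_\al\|\Lambda^{\al/2}u\|_{L^2}^2$. By duality, $\|\Lambda^{-\al/2}\nabla v\|^2_{L^2}\le|P|H_\al\int|\nabla v|^2d^\al$.
\end{proof}

Our test functions are built from
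\begin{align}\label{test}
v=d^{-\al/2}\chi\Big(\log\frac1d\Big),\qquad\chi(t)=\sin\frac{\pi(t-t_0)}\ell\ \text{ on }[t_0,t_0+\ell],\qquad\chi=0\ \text{ elsewhere}.
\end{align}
Functions that come from non-overlapping intervals are orthogonal for $q_P$. Using polar coordinates around each point of $P$, we get
\begin{align}\label{energy}
\int|\nabla v|^2d^\al\,dx\le2\pi|P|\int\Big(\chi'+\frac\al2\chi\Big)^2dt=2\pi|P|\Big(\frac{\pi^2}{\ell^2}+\frac{\al^2}4\Big)\int\chi^2dt .
\end{align}

\subsection{Step 2}

Choose $x_0\in\pa D$ with $a(x_0)=\delta$. For part (a) of Theorem \ref{thm:index} let $P=\{x_0,\bar x_0\}$, and for part (b) let $P$ be the orbit of $x_0$ under $\mathbb D_m$. In both cases $a=\delta$ on $P$. By \eqref{modulus} and \eqref{basic},
\[a\le C_1L_\al\,d^{1-\al}\quad\text{on }\pa D\cap\{\delta\le d\le\delta^{1/2}\},\qquad L_\al=\min\{L,1/\al\}.\]
The curve $\pa D$ is connected and has diameter at least $1$. So for large $L$, the $1$-Lipschitz function $d$ takes on it every value in $[0,\delta^{1/2}]$. If $[t_0,t_0+\ell]\subset[L/2,L]$, it follows that
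\[\int_{\pa D}\frac{v^2}a\,ds\ge\frac1{C_1L_\al}\int\chi^2dt .\]

Take $\ell=A\sqrt L$. Since $1/L_\al=\max\{1/L,\al\}$, we have
\[\frac{\pi^2}{\ell^2}+\frac{\al^2}4\le\Big(\frac{\pi^2}{A^2}+\frac\al4\Big)\frac1{L_\al}.\]
Therefore, if $A$ is large and $\al$ is small, both depending only on an upper bound for $|P|$, \eqref{energy} yields
\begin{align}\label{negative}
q_P(v)\le-\frac1{2C_1L_\al}\int\chi^2dt\le-\frac1{2C_1L}\int\chi^2dt .
\end{align}

The interval $[L/2,L]$ contains $\lfloor\sqrt L/(2A)\rfloor$ non-overlapping intervals of length $\ell$. The corresponding functions $v$ are even, and $q_P$ is negative definite on their span. The condition $\int_{\pa D}v/a\,ds=0$ removes at most one dimension. Lemma \ref{lem:local} now gives $n(p)\ge\sqrt L/(2A)-2$, which proves Theorem \ref{thm:index}(a).

\subsection{Step 3}

Let $p$ be as in Theorem \ref{thm:index}(b), and write $\theta=\arg x$. Suppose that $P$ and $v$ are invariant under $\mathbb D_m$ and that $v$ vanishes near the origin. Then $v\cos\theta/a$ is even and has zero rotational average.

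The complex bilinear extension of $q_P$ is invariant under the rotation by $2\pi/m$. Its value on the pair $(ve^{i\theta},ve^{i\theta})$ is multiplied by $e^{4\pi i/m}\ne1$ under that rotation, so this value is zero. Thus $q_P(v\cos\theta)=q_P(v\sin\theta)$, and
\begin{align}\label{twist}
2q_P(v\cos\theta)=q_P(v)+|P|H_\al\int\frac{v^2d^\al}{|x|^2}\,dx .
\end{align}
We distinguish two cases, according to the size of $\rho=\min_{\pa D}|x|$.

\medskip
\noindent\underline{Case $\rho\ge\delta^{1/8}$.} We use the functions of Step 2. On their supports $d^2\le\delta$ and $|x|\ge\rho/2$, so the last term of \eqref{twist} is at most $C\delta^{3/4}\int\chi^2$. For large $L$ it is absorbed by \eqref{negative}. Hence $n^\perp(p)\ge\lfloor\sqrt L/(2A)\rfloor$.

\medskip
\noindent\underline{Case $\rho<\delta^{1/8}$.} Now we use the annulus $\rho<|x|<1$. Define
\[G^*(r)=\sup\{G(x,y):\ x,y\in W,\ |x|=1,\ |y|=r\},\qquad B_\al=\int_0^\infty G^*(r)\,r\,dr .\]
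On $J$, the radius $r=|x|$ decreases from $1$ to $\rho$, and $f\,ds=r\,|dr|$. Since $G$ is homogeneous of degree $-\al$, \eqref{jacobi} gives $af\le B_\al r^{2-\al}$. Consequently
\[\frac{ds}a\ge\frac{r^{\al-1}|dr|}{B_\al}\qquad\text{on }J .\]

In \eqref{test} take $P=\{0\}$, $\ell=\pi$ and $[t_0,t_0+\pi]\subset[0,L/8]$. The boundary consists of $2m$ copies of $J$, so \eqref{energy} and \eqref{twist} give
\[2q_P(v\cos\theta)\le\Big[2\pi H_\al\Big(2+\frac{\al^2}4\Big)-\frac{2m}{B_\al}\Big]\int\chi^2dt .\]
By Lemma \ref{lem:B}, the bracket is continuous at $\al=0$, where it equals
\[4\pi-8m\cot\frac\pi m\le4\pi-8\sqrt3<0 .\]
For small $\al$ we conclude that $n^\perp(p)\ge\lfloor L/(8\pi)\rfloor$. This completes the proof of Theorem \ref{thm:index}. \qed

\subsection{Step 4}

Let $\Omega(\ep)$ be the first component of $\beta_m(\ep)$. If $\al=0$, Lemma \ref{lem:pitchfork} gives $\Omega''(0)=-\frac{m-1}2$. By Lemma \ref{lem:V} and the implicit function theorem, $\Omega''(0)$ is continuous at $\al=0$. So for small $\al$ we have $\Omega'(\ep)\ne0$ for small $\ep\ne0$.

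At such a point $DF$ is onto, and its kernel is spanned by $\beta_m'(\ep)$, whose first component is not zero. Hence $D_hF$ is injective and the point is nondegenerate. By Lemma \ref{lem:cont}, the degenerate parameters of the whole curve have no accumulation point.

Fix $\al_0(m)$ so that this conclusion and Theorem \ref{thm:index}(b) hold for $\al<\al_0(m)$. By Theorem \ref{thm:global}(b) and (c),
\[n^\perp(p(s))\to\infty\qquad\text{as }s\to\infty .\]
On each interval of nondegenerate parameters, $n^\perp$ is constant. So there are degenerate parameters $s_j\to\infty$ such that $n^\perp$ takes different values on the two sides of $s_j$. Since $\delta(p(s_j))\to0$, infinitely many of the points $p(s_j)$ are distinct.

\subsection{Step 5}

It is classical that a change of Morse index forces bifurcation when the branch is a graph over the parameter; see \cite{CL}. Our branch may turn, so we compare two indices.

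We use three properties of the Conley index \cite{Co}. It is constant in a family of flows with a common isolating neighborhood. For a nondegenerate critical point of a negative gradient flow, it is a pointed sphere whose dimension is the Morse index. The homology indices of an attractor, of the whole invariant set and of the dual repeller form a long exact sequence.

\begin{lemma}\label{lem:branch}
Let $\beta$ be an arc of $m$-fold V-states through $p$, nondegenerate for $t\ne0$. Suppose that $n^\perp(\beta(t))$ takes different values for $t<0$ and for $t>0$. Then $\ker Q_p$ contains a function that is not $m$-fold symmetric, and $p$ is a limit of points of $\cS$ that are not on $\beta$.
\end{lemma}

\begin{proof}
We use the reduction at $p=(\Omega_0,D)$. Let $N^\sharp$ be the space of $2\pi/m$-periodic elements of $N$. For $\xi\in N^\sharp$, the function $w(\Omega,\xi)$ is $2\pi/m$-periodic by uniqueness, so $g(\Omega,\xi)\in N^\sharp$. Thus the critical points of the restriction $e^\sharp$ of $e$ to $N^\sharp$ are exactly the $m$-fold solutions.

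Let $i_\pm$ and $i^\sharp_\pm$ be the Morse indices of $e$ and $e^\sharp$ at $\beta(t)$ for $\pm t>0$. By \eqref{schur} and its analogue for $m$-fold functions,
\[n^\perp(\beta(t))=n^\perp(p)+i_\pm-i_\pm^\sharp .\]
The hypothesis therefore says that
\begin{align}\label{jump}
i_+-i_-\ne i^\sharp_+-i^\sharp_- .
\end{align}
In particular $N\ne N^\sharp$, which is the first claim.

Assume that all the zeros of $g$ near $(\Omega_0,0)$ lie on $\beta$. Near a nondegenerate point the zeros form a graph over $\Omega$, and $\beta$ is injective. So $\Omega$ is strictly monotone on each half of $\beta$. Hence $0$ is the only critical point of $e(\Omega_0,\cdot)$ in a small closed ball $B\subset N$, and $B$ isolates $\{0\}$ for the flow $\dot\xi=-\nabla_\xi e(\Omega_0,\xi)$. It remains an isolating neighborhood for $\Omega$ near $\Omega_0$, with the same Conley index. The same holds for $e^\sharp$ in $B\cap N^\sharp$. The two functions have the same critical points and the same critical values.

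Suppose first that $\Omega$ is monotone through $t=0$. Then there is exactly one critical point for each $\Omega$ near $\Omega_0$. So $i_+=i_-$ and $i_+^\sharp=i_-^\sharp$, contrary to \eqref{jump}.

Otherwise $\beta$ turns at $t=0$. For $\Omega$ on one side of $\Omega_0$ there is no critical point, so both Conley indices are trivial. For a fixed $\Omega$ on the other side there are two critical points $\xi_\pm$, one on each half of $\beta$. Reversing $t$ if necessary, we may assume that $e(\Omega,\xi_-)\le e(\Omega,\xi_+)$. Then $(\xi_-,\xi_+)$ is an attractor--repeller pair in the maximal invariant set of each flow. The exact sequences give $i_+=i_-+1$ and $i^\sharp_+=i_-^\sharp+1$. This again contradicts \eqref{jump}.
\end{proof}

Apply the lemma to the arc $\beta$ at $s_j$. By the proof of Lemma \ref{lem:cont}, the image of $\beta$ is a real analytic set germ in the reduced variables. So $\{g=0\}\setminus\beta$ is semianalytic, and $p(s_j)$ is in its closure. The curve selection lemma \cite{Lo} states that a point in the closure of a semianalytic set is the initial point of an analytic curve that otherwise lies in the set. This gives $p_j$. Its patches are analytic by Lemma \ref{lem:analytic}.

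It remains to check that $p_j(t)$, for small $t>0$, is not similar to a patch $D(s)$ with $s$ near $s_j$. The area and the centroid are fixed, and $D(s)$ has a reflection symmetry, so the similarity could be taken to be a rotation about the origin. By Theorem \ref{thm:global}(b), $D(s)$ has exactly $m$ axes of symmetry, so the angle would be a multiple of $\pi/m$. An even multiple would put $p_j(t)$ on $\beta$, since a noncircular patch determines its angular velocity. An odd multiple exchanges the directions of the maxima and minima of $|x|$, which is impossible near $D(s_j)$. This proves Theorem \ref{thm:main}. \qed

\section{Continuation of the perturbation from ellipses}\label{sec:ellipses}

Here we prove Theorem \ref{thm:ellipses}. Let $\al=0$. The ellipse with semiaxes $A$ and $B=rA$ rotates with $\Omega=\frac{1-q^2}4$, where $q=\frac{1-r}{1+r}$. In its interior,
\[\Psi=\frac{B^2x_1^2+A^2x_2^2}{2(A+B)^2}+\text{const}.\]
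With $z(\eta)=\frac{A+B}2(e^{i\eta}+qe^{-i\eta})$ we get $a=\Omega|z'|$ and
\[|z(\eta)-z(\eta')|=\frac{A+B}2\,|e^{i\eta}-e^{i\eta'}|\,|1-qe^{-i(\eta+\eta')}| .\]
Write $\vp\,ds=\sum_{k\ge1}\vp_k\cos(k\eta)\,d\eta$ and expand the logarithms. This gives
\begin{align*}
Q(\vp)=\sum_{k\ge1}\frac{\pi}{2k}\,d_k(q)\,\vp_k^2,\qquad d_k(q)=\frac{k(1-q^2)}2-1-q^k ,
\end{align*}
in agreement with \cite{CCG,HM}. For $0<q<1$, $d_k(q)$ increases strictly with $k$, and $d_k'(q)<0$. So at $r=r(k)$ the kernel is spanned by the $k$-th mode, and $Q$ on that mode crosses zero with nonzero derivative in $\Omega$.

In the chart at this ellipse, the ellipses form an analytic graph over $\Omega$. After subtracting it we have $g=\xi\tilde g$ with $\pa_\Omega\tilde g\ne0$, as in Step 4 of Section \ref{sec:global}. Hence exactly one arc crosses the family of ellipses, and its other points are regular. By uniqueness it is, up to dilations, the branch of \cite{CCG,HM}.

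Apply Lemma \ref{lem:cont} to this arc. Ellipses and disks occur only at isolated parameters. If the curve is not periodic, Lemma \ref{lem:proper} and the continuity of $\delta$ give $\delta\to0$ at both ends. Then $n\to\infty$ by Theorem \ref{thm:index}(a). This proves (a).

For (b) we use a symmetry argument, as Dritschel, Hmidi and Renault \cite{DHR} did for the shallow-water model. Keep the chart and the space $N$ of the ellipse, and let $\al$ vary. By Lemma \ref{lem:V}, the reduction persists for small $\al$, and $g$ and its derivatives converge as $\al\to0$.

The shift $\sigma\mapsto\sigma+\pi$ commutes with $F$, and it acts on $N$ as $-1$ because $k$ is odd. Thus $g$ is odd in $\xi$, so $g=\xi\tilde g$ for every small $\al$. The line $\xi=0$ consists of $2$-fold V-states. Since $\pa_\Omega\tilde g\ne0$, the equation $\tilde g=0$ defines a curve $\Omega=\Omega(\xi)$ that crosses this line. Its patches are analytic by Lemma \ref{lem:analytic}. For $\xi\ne0$ they are not invariant under the rotation by $\pi$, which is the only nontrivial rotational symmetry possible near a noncircular ellipse. \qed

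\appendix

\section{Basic integrals and expansions}

\begin{lemma}\label{lem:B}
For $m\ge3$ we have $B_0=\frac14\tan\frac\pi m$, and $B_\al\to B_0$ as $\al\to0$.
\end{lemma}

\begin{proof}
For $\al=0$,
\[G(x,y)=\frac1{2\pi}\log\frac{|x^m-\bar y^m|}{|x^m-y^m|},\qquad G^*(e^t)=\frac1{2\pi}\log\frac{1+e^{mt}}{|1-e^{mt}|}=\frac1\pi\sum_{k\ge1\text{ odd}}\frac{e^{-km|t|}}k .\]
By the partial fraction expansion of the tangent,
\[B_0=\int_\R G^*(e^t)e^{2t}dt=\frac1\pi\sum_{k\ge1\text{ odd}}\frac{2m}{k^2m^2-4}=\frac14\tan\frac\pi m .\]

For $r\ne1$, $G^*(r)$ is continuous in $\al$. Let $\al\le\frac12$. For $r\le2$ we have $G^*(r)\le C|r-1|^{-1/2}$. For $|y|\ge2$, the function $G(\cdot,y)$ is smooth in the closed unit disk and vanishes on $m$ lines through the origin, so it vanishes to order $m$ there. Since $|\nabla^mK(x)|\le C|x|^{-m}$ for $|x|\ge1$, we get $G^*(r)\le Cr^{-m}$ for $r\ge2$. As $m\ge3$, dominated convergence applies.
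\end{proof}

The following expansion is classical at the formal level.

\begin{lemma}\label{lem:pitchfork}
For $\al=0$ and $m\ge2$, the arc $\beta_m$ satisfies $\Omega(\ep)=\Omega_m-\frac{m-1}4\ep^2+O(\ep^3)$.
\end{lemma}

\begin{proof}
Expanding the logarithm, we have near the origin
\[\psi_{D_h}=\text{const}+\frac{|x|^2}4-\sum_{k\ge1}\frac{M_k}{2k}|x|^k\cos(k\theta),\qquad M_k=\frac1\pi\int_\T\cos(k\sigma)\int_0^{h(\sigma)}(1+2t)^{-k/2}\,dt\,d\sigma .\]
Let $h$ be a trigonometric polynomial of fixed degree with small, possibly complex, coefficients. Shifting $\sigma$ to $\sigma\pm i$ gives $|M_k|\le Ce^{-k/2}$. So the series converges uniformly for $|x|\le\frac32$, and for real $h$ it represents $\psi_{D_h}$ on $\overline{D_h}$ by unique continuation. For such $h$ we may therefore expand term by term in
\begin{align}\label{series}
2F=(1-2\Omega)h-\sum_{k\ge1}\frac{M_k}k(1+2h)^{k/2}\cos(k\sigma)+\text{const}.
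\end{align}

Along $\beta_m$, the coefficient of $\cos(m\sigma)$ in $h$ is exactly $\ep$. The terms of \eqref{series} that are quadratic in $\cos(m\sigma)$ contain only the frequencies $0$ and $2m$. Hence
\[h=\ep\cos(m\sigma)+b_2\ep^2\cos(2m\sigma)+O(\ep^3),\qquad1-2\Omega=\frac1m+\omega_2\ep^2+O(\ep^3),\]
for some numbers $b_2$ and $\omega_2$. The remainder in $h$ does not contribute to the coefficient of $\ep^3\cos(m\sigma)$ in $F$, so we drop it. The inner integral in $M_k$ is $h-\frac k2h^2+\frac{k(k+2)}6h^3+\dots$, which gives
\[M_m=\ep+\Big(\frac{m(m+2)}8-\frac{mb_2}2\Big)\ep^3+O(\ep^4),\qquad M_{2m}=\Big(b_2-\frac m2\Big)\ep^2+O(\ep^3).\]
All other $M_k$ are $O(\ep^3)$.

The coefficient of $\ep^2\cos(2m\sigma)$ in \eqref{series} vanishes when $\frac{b_2}m=\frac1{2m}(b_2-\frac m2)+\frac12$. Thus $b_2=\frac m2$ and $M_{2m}=O(\ep^3)$. Using $(1+2h)^{m/2}=1+mh+\frac{m(m-2)}2h^2+\dots$, the coefficient of $\ep^3\cos(m\sigma)$ then gives
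\[\omega_2=\Big(\frac{m+2}8-\frac{b_2}2\Big)+\frac{b_2}2+\frac{3(m-2)}8=\frac{m-1}2 .\qedhere\]
\end{proof}

\end{document}
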